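\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\N}{\mathbb N}
\newcommand{\af}{\mathfrak a}
\newcommand{\bfr}{\mathfrak b}
\newcommand{\gf}{\mathfrak g}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cW}{\mathcal W}
\newcommand{\PW}{\operatorname{PW}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\e}{\varepsilon}

\begin{document}
\title[The image of the $L^p$-Schwartz spaces]{Fourier and Radon transform on real symmetric varieties: the image of the $L^p$-Schwartz spaces}
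\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Let
$$Y=G/H$$
be a semisimple real symmetric variety of arbitrary rank. We study its $L^p$-Schwartz spaces
$$\cS(Y)\subset\cC^p(Y)\subset\cC^2(Y)\qquad(0<p<2),$$
which lie between the rapidly decreasing functions and the Harish-Chandra Schwartz space.

The Plancherel theorem splits $L^2(Y)$ into series,
$$L^2(Y)=\bigoplus_{[F]}L^2(Y)_{[F]},$$
and attaches to a function $f$ a tuple of Fourier transforms $\cF f=(\cF_Ff)_F$. Here $F$ runs over the sets of simple restricted roots, and $\cF_Ff$ is a function on a vector space $i\af_F^*$. The component $\cF_\emptyset f$ belongs to the most continuous part. It carries the same information as the horospherical Radon transform $\cR f$.

Kr\"otz \cite{Kr} studied $\cR$ on the space $\cA$ of analytic vectors of $L^1(Y)$, and asked how $\cA$ and similar spaces meet the series. Behind this question lies the problem of reading off the decay of $f$ from $\cF f$. We solve it for functions of any finite type $\tau$ under a maximal compact subgroup. Let $W$ be the restricted Weyl group and put
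$$\e=\tfrac2p-1,\qquad B_p=\conv(W\e\rho),\qquad T_F=(B_p\cap\af_F^*)+i\af_F^*.$$
We prove the following.
\begin{itemize}
\item The transform $\cF$ is a topological isomorphism from $\cC^p(Y,\tau)$ onto the space of tuples which, after multiplication by fixed polynomials, are holomorphic Schwartz functions on the closed tubes $T_F$, and which satisfy the linear relations that hold among the Eisenstein integrals on these tubes (Theorem \ref{main}).
\item This gives the kernel and the image of $\cR$ on $\cC^p(Y,\tau)$ for $p\le1$, and its image on $\cS(Y,\tau)$ (Corollary \ref{radon}).
\item The closure of $\cC^p(Y)\cap L^2(Y)_{[F]}$ is given by an inequality on exponents (Theorem \ref{closure}). In particular $\cA$ meets the most continuous part in a dense subspace, as conjectured in \cite{Kr}. The companion conjecture, on series induced from integrable representations, is false (Subsection \ref{group}).
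\end{itemize}

For Riemannian spaces the first result is due to Trombi and Varadarajan \cite{TV} and Eguchi \cite{E}, with a short proof in the spherical case by Anker \cite{An}. Groups of real rank one were treated by Trombi \cite{T} and Barker \cite{Ba}, hyperbolic spaces by Andersen \cite{And}, and the problem for spaces of split rank one is the subject of recent work of Pusti and Sitiraju \cite{PS}. For general $Y$ the two ends of the scale are known: the case $p=2$ is due to Delorme \cite{D} and van den Ban and Schlichtkrull \cite{BS4}, and the case of compact support to van den Ban and Schlichtkrull \cite{BS5}, extending Arthur \cite{Ar}.

In the proof we move contours along the ray through $-\rho$. Starting from the Plancherel formula at the origin, we get an expansion of $f$ which only uses the data on the tubes. Starting from the inversion formula of \cite{BS2} at infinity, we get an expansion whose terms visibly decay. We show that the two agree at $-\e\rho$, term by term. Contour shifts to orthogonal projections go back to Langlands; we have learned from their use in \cite{HO,BS3}, and from the cancellation of residues by linear relations in \cite{Ar,BS5}. A related theory for automorphic forms is due to Franke \cite{Fr}.

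\section{Real symmetric varieties}

\subsection{Notation}

Let $G$ be a connected semisimple Lie group with finite center, and $H$ an open subgroup of the fixed point group of an involution. Choose a commuting Cartan involution, with fixed point group $K$. Write $\gf=\mathfrak k+\mathfrak p=\mathfrak h+\mathfrak q$ and let $\af\ne0$ be maximal abelian in $\mathfrak p\cap\mathfrak q$. We fix simple roots $\Delta$ for the roots of $\af$ in $\gf$, with chamber $\af^+$, half sum $\rho$, nilpotent group $N$ and Weyl group $W$. The Killing form identifies $\af$ with $\af^*$. We write $\lambda\le\mu$ if $\lambda(X)\le\mu(X)$ for all $X\in\af^+$.

Let $y_o=H$, and let $\cW\subset N_K(\af)$ represent the cosets of $W$ modulo the subgroup realized in $K\cap H$. Every $y\in Y$ has the form
$$y=k\exp(X)v\cdot y_o\qquad(k\in K,\ v\in\cW)$$
with a unique $X=X(y)\in\overline{\af^+}$. The invariant measure has density $O(e^{2\rho(X)})$ in these coordinates. We put $|y|=|X(y)|$, and $|k\exp Z|=|Z|$ for $Z\in\mathfrak p$. Then $|X(gy)-X(y)|\le|g|$. The distance to the walls is measured by
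$$\delta(X)=\min\{1,\ \alpha(X):\alpha\in\Delta\}.$$

A \emph{flat} is a subspace $V\subset\af^*$ defined by the vanishing of some roots. The flat defined by $F\subset\Delta$ is $\af_F^*$. The orthogonal projection $p_V$ onto $V$ is the average over a subgroup of $W$. Hence
\begin{equation}\label{proj}
p_V\eta\in\conv(W\eta),\qquad\text{and}\qquad p_V\eta\ge\eta\ \text{ if $\eta$ is antidominant.}
\end{equation}
Let $\Pi(V)$ be the set of products of nonconstant functions $\la\nu,\alpha\ra-c$ on $V_\C$, with $\alpha$ a root and $c\in\R$. We often divide by such a polynomial $\pi$, using that a holomorphic function $g$ satisfies
\begin{equation}\label{div}
|g(\nu)|\le C_\pi r^{-\deg\pi}\sup_{|\nu'-\nu|\le r}|\pi g(\nu')|\qquad(0<r\le1).
\end{equation}

\subsection{Eisenstein integrals}

Fix a finite dimensional unitary representation $(\tau,\cH_\tau)$ of $K$. A function $f:Y\to\cH_\tau$ is $\tau$-spherical if $f(ky)=\tau(k)f(y)$. It is determined by the tuple $f(X)=(f(\exp(X)v\cdot y_o))_{v\in\cW}$.

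For $0<p\le2$, let $\cC^p(Y,\tau)$ be the Fr\'echet space of smooth $\tau$-spherical functions with
$$\sup_{y\in Y}\,(1+|y|)^ne^{\frac2p\rho(X(y))}|uf(y)|<\infty\qquad(n\in\N,\ u\in U(\gf)).$$
The intersection of these spaces is $\cS(Y,\tau)$.

For $F\subset\Delta$, let $\cH_F$ be the finite dimensional Hilbert space of spherical functions in the discrete spectra of the Levi spaces attached to $F$. Let
$$E_F(\nu,y)\in\operatorname{Hom}(\cH_F,\cH_\tau)\qquad(\nu\in\af^*_{F,\C})$$
be the normalized Eisenstein integral of \cite{BS4}. It is meromorphic in $\nu$. Put $E_F^*(\nu,y)=E_F(-\bar\nu,y)^*$ and
$$\cF_Ff(\nu)=\int_YE_F^*(\nu,y)f(y)\,dy,\qquad \cJ_F\varphi(y)=\int_{i\af_F^*}E_F(\nu,y)\varphi(\nu)\,d\nu .$$
We use the following five published facts.

\smallskip\noindent
(E1) \emph{Expansion} (\cite{BS1} and \cite[\S\S2--4]{BS2}). For $X\in\af^+$,
$$E_\emptyset(\lambda,X)=\sum_{w\in W}E_+(w\lambda,X)C(w,\lambda),$$
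$$E_+(\lambda,X)=\sum_{\mu\in\N\Delta}\Gamma_\mu(\lambda)e^{(\lambda-\mu-\rho)(X)}.$$
For each $R$ there are $\pi\in\Pi(\af^*)$ and $n$ such that, on $|\re\lambda|\le R$, the functions $\pi\Gamma_\mu$, $\pi C(w,\cdot)$ and $\pi E_\emptyset(\cdot,y)$ are holomorphic. They are bounded by a constant times $(1+|\lambda|)^n$, multiplied by $(1+|\mu|)^n$, $1$ and $e^{n|y|}$ respectively.

\smallskip\noindent
(E2) \emph{Differential operators} (\cite{BS0,BS4}). Let $\bfr\supset\af$ be a Cartan subspace of $\mathfrak q$, with real form $\bfr_\R=\af+i(\bfr\cap\mathfrak k)$ and Weyl group $W_\bfr$. Every element of $W$ extends to an element of $W_\bfr$. The invariant differential operators $D_h$ on $Y$ correspond to the $W_\bfr$-invariant polynomials $h$ on $\bfr_\C^*$. The space $\cH_\emptyset$ is a direct sum of components, indexed by finitely many $\Lambda\in\bfr_\R^*$ orthogonal to $\af^*$, on which
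$$\cF_\emptyset(D_hf)(\lambda)=h(\lambda+\Lambda)\cF_\emptyset f(\lambda).$$
The Casimir operator $\Omega$ acts on $E_F(\nu,\cdot)$ and on $\cF_Ff(\nu)$ through $\omega_F(\nu)=\la\nu,\nu\ra+\omega_F(0)$, where $\omega_F(0)$ is Hermitian.

\smallskip\noindent
(E3) \emph{Inversion} (\cite[Thm.~4.7]{BS2}). If $f\in C_c^\infty(Y,\tau)$, $X\in\af^+$ and $\eta$ is sufficiently antidominant, then
$$f(X)=|W|\int_{\eta+i\af^*}E_+(\lambda,X)\cF_\emptyset f(\lambda)\,d\lambda.$$
By (E1) and density this also holds for $f\in\cS(Y,\tau)$.

\smallskip\noindent
(E4) \emph{Residues} (\cite[\S10]{BS2}, \cite[\S\S8, 21]{BS4}). For $\psi\in\cH_F$, the function $E_F(\nu,y)\psi$ arises from $E_\emptyset$ by a Laurent functional with real support. That is, it is a finite sum of expressions
$$\partial(u)[\pi E_\emptyset(\cdot,y)\psi'](\nu+b),$$
where $b\in\af^*$ is orthogonal to $\af_F^*$ and $\partial(u)$ differentiates in directions orthogonal to $\af_F^*$. The polynomial $\pi\in\Pi(\af^*)$ vanishes, to any sufficiently high order, on the root hyperplanes containing $b+\af_F^*$.

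\smallskip\noindent
(E5) \emph{Plancherel theorem} (\cite{D}, \cite[\S\S18--23]{BS4}). For $\nu\in i\af_F^*$ the function $E_F(\nu,\cdot)$ is regular and tempered. The maps $\cF_F$ and $\cJ_F$ are continuous between $\cC^2(Y,\tau)$ and the $\cH_F$-valued Schwartz functions on $i\af_F^*$, and also between the $L^2$-spaces. There are $c_F>0$ with
$$f=\sum_Fc_F\cJ_F\cF_Ff.$$
If $w\af_F^*=\af_{F'}^*$, one calls $F$ and $F'$ associated, and there are unitary maps $C_F(w,\nu)$ with $E_{F'}(w\nu,\cdot)C_F(w,\nu)=E_F(\nu,\cdot)$. The image of $\cC^2(Y,\tau)$ under $\cF$ consists of the tuples of Schwartz functions with
\begin{equation}\label{fe}
\varphi_{F'}(w\nu)=C_F(w,\nu)\varphi_F(\nu).
\end{equation}
The space $L^2(Y,\tau)_{[F]}$ is the image of $\cJ_F$, and also the common kernel of the $\cF_{F'}$ with $F'$ not associated to $F$. On it $\cJ_F\cF_F$ is a positive scalar.

\subsection{Series}

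By a \emph{series} on a flat $V$ we mean a matrix valued function
$$\Psi(\nu,X)=\sum_{\xi\in\Xi-\N\Delta}q_\xi(\nu,X)e^{(\nu+\xi-\rho)(X)}\qquad(\nu\in V_\C,\ X\in\af^+)$$
of the following kind. The set $\Xi\subset\af^*$ is finite. The $q_\xi$ are polynomials in $X$ of bounded degree, meromorphic in $\nu$. For each $R$ there are $\pi\in\Pi(V)$ and $n$ such that the coefficients of $\pi q_\xi$ are holomorphic and $O((1+|\xi|)^n(1+|\nu|)^n)$ on $|\re\nu|\le R$.

The $\xi$ with $q_\xi\ne0$ are the \emph{exponents} of $\Psi$. By Cauchy's estimates, a Laurent coefficient of a series along a real translate of a smaller flat is a series on that flat. Summing geometric series gives, for any $\xi_0\in\af^*$ and a suitable $n'$,
\begin{equation}\label{sum}
\sum_{\xi\in\Xi-\N\Delta,\ \xi\le\xi_0}(1+|\xi|)^ne^{\frac12(\xi-\xi_0)(X)}\le C\delta(X)^{-n'}.
\end{equation}

\begin{lem}\label{split}
One has $E_F(\nu,X)=\sum_w\Psi_{F,w}(w\nu,X)$, where $w$ runs over the restrictions of elements of $W$ to $\af_F^*$, and $\Psi_{F,w}$ is a series on $w\af_F^*$ with exponents $\xi\le0$.
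\end{lem}

\begin{proof}
Insert (E1) into (E4) and collect the summands according to $w|_{\af_F^*}$. For generic imaginary $\nu$ the vectors $w\nu$ are distinct. The function $E_F(\nu,\cdot)$ is then tempered, so all its exponents satisfy $\xi\le0$ by Casselman's criterion \cite{B}. The remaining coefficients vanish for these $\nu$, hence identically.
\end{proof}

\section{Function spaces and the definition of the Fourier transform}

\subsection{Estimates across the walls}

Series give estimates that blow up at the walls of $\af^+$. The next lemma repairs this.

On $\tau$-spherical functions, $\Omega$ differs by a constant matrix from the elliptic operator $\sum Z_j^2$, where $(Z_j)$ is an orthonormal basis of $\gf$ adapted to $\mathfrak k+\mathfrak p$. So $e^{t\Omega}$ is, up to a matrix factor, convolution with the heat kernel $k_t$ of $G$. For every $\beta$ and $u\in U(\gf)$ one has (see \cite{R})
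\begin{equation}\label{heat}
\int_G|uk_t(g)|e^{\beta|g|}\,dg\le Ct^{-\frac12\deg u}\qquad(0<t\le1).
\end{equation}

\begin{lem}\label{walls}
Let $m>0$ be a $K$-invariant function on $Y$ with $m(gy)\le\beta e^{\beta|g|}m(y)$. Let $f$ be smooth and $\tau$-spherical, with $\Omega^kf=O(e^{\beta|y|})$ for all $k$. Assume that
$$|e^{t\Omega}\Omega^kf(y)|\le M_k\,\delta(X(y))^{-n}m(y)\qquad(0<t\le1,\ k\ge0).$$
Then for $u\in U(\gf)$ and $k>\frac12(n+\deg u)$,
$$|uf(y)|\le C\max(M_0,\dots,M_k)\,m(y),$$
where $C$ depends only on $\tau,\beta,n,k$ and $u$.
\end{lem}

\begin{proof}
Fix $y_1\in Y$ and put $\|\phi\|=\sup_{g\in G}e^{-\beta|g|}|\phi(gy_1)|$. By \eqref{heat}, $\|ue^{t\Omega}\phi\|\le Ct^{-\frac12\deg u}\|\phi\|$. Hence $S(t)=\|e^{t\Omega}\Omega^kf\|$ is bounded on $(0,1]$.

For $0<r\le1$, any point of $Y$ can be moved to a point with $\delta\ge r$ by a group element of length $O(r)$. By the mean value theorem, and the above bound for first derivatives,
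$$S(t)\le Cr^{-n}M_km(y_1)+Crt^{-1/2}S(t/2).$$
Take $r=\theta t^{1/2}$ with $C\theta2^{n/2}\le\frac12$, multiply by $t^{n/2}$ and take the supremum over $t$. The last term can be absorbed, and $S(t)\le Ct^{-n/2}M_km(y_1)$. Therefore
$$\|ue^{t\Omega}\Omega^kf\|\le Ct^{-\frac12(n+\deg u)}M_km(y_1).$$
Now apply $u$ to Taylor's formula
$$f=\sum_{j<k}\frac{(-1)^j}{j!}e^{\Omega}\Omega^jf+\frac{(-1)^k}{(k-1)!}\int_0^1t^{k-1}e^{t\Omega}\Omega^kf\,dt$$
and evaluate at $y_1$.
\end{proof}

\begin{prop}\label{bound}
For each $R$ there are $\pi\in\Pi(\af_F^*)$ and $n$ such that, for $|\re\nu|\le R$ and $y\in Y$,
$$|\pi(\nu)E_F(\nu,y)|\le C(1+|\nu|)^n(1+|y|)^n\max_{w\in W}e^{(w\re\nu-\rho)(X(y))}.$$
\end{prop}

\begin{proof}
By Lemma \ref{split} and \eqref{sum}, this holds with an additional factor $\delta^{-n'}$. By (E1) and (E4), the functions $\pi E_F(\nu,\cdot)$ have an exponential growth rate independent of $\nu$. The operator $e^{t\Omega}\Omega^k$ acts on them through $e^{t\omega_F(\nu)}\omega_F(\nu)^k$, which is $O((1+|\nu|)^{2k})$ uniformly for $0<t\le1$. So Lemma \ref{walls} applies.
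\end{proof}

\subsection{Definition of the Fourier transform}

From now on $0<p<2$, and $\e$, $B_p$, $T_F$ are as in the introduction. Note that $B_p=-B_p$ is a neighborhood of $0$.

Let $\pi_F\in\Pi(\af_F^*)$ have least degree such that $\pi_FE_F^*$ is holomorphic near $T_F$. By (E5) it has no zeros on $i\af_F^*$. Let $\cS(T_F)$ be the Fr\'echet space of holomorphic functions on the interior of $T_F$ all of whose derivatives extend continuously to $T_F$ and decrease rapidly.

Consider tuples $\varphi=(\varphi_F)_{F\subset\Delta}$ with $\pi_F\varphi_F\in\cS(T_F)\otimes\cH_F$, and finite sums
$$\ell(\varphi)=\sum_j\ell_j\bigl(\partial(u_j)(\pi_{F_j}\varphi_{F_j})(\nu_j)\bigr)\qquad(\nu_j\in T_{F_j},\ \ell_j\in\cH_{F_j}^*).$$
We call $\ell$ an \emph{Arthur--Campoli relation} if it annihilates the tuple $(E_F^*(\cdot,y)e)_F$ for all $y\in Y$ and $e\in\cH_\tau$. Equivalently, $\ell(\cF f)=0$ for all $f\in C_c^\infty(Y,\tau)$. A relation may involve several $F$, and points on the boundaries of the tubes.

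Let $\PW^p(Y,\tau)$ be the space of tuples annihilated by all these relations, with the topology of $\bigoplus_F\cS(T_F)\otimes\cH_F$. By linear algebra, a tuple satisfies the relations if and only if it agrees with some $\cF f$, $f\in C_c^\infty(Y,\tau)$, to any given order on any given finite set. It follows that multiplication by $e^{t\omega_F}\omega_F^k$ preserves $\PW^p(Y,\tau)$: on a finite jet it acts as a polynomial in $\Omega$. For fixed $k$ these multipliers are equicontinuous for $0<t\le1$.

\begin{prop}\label{forward}
The map $\cF:\cC^p(Y,\tau)\to\PW^p(Y,\tau)$ is well defined, continuous and injective.
\end{prop}

\begin{proof}
Apply \eqref{div} and Cauchy's estimates to Proposition \ref{bound}, on balls of radius $c/(1+|y|)$. For $\nu\in T_F$ and a suitable $n=n(u)$ this gives
$$|\partial(u)(\pi_FE_F^*)(\nu,y)|\le C(1+|\nu|)^n(1+|y|)^ne^{(\e-1)\rho(X(y))}.$$
Since $(\e-1)-\frac2p+2=0$, the integrals defining $\partial(u)(\pi_F\cF_Ff)$ converge and have polynomial growth, continuously in $f$. Replacing $f$ by $\Omega^kf$ yields rapid decrease. The relations pass under the integral sign, and injectivity follows from (E5).
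\end{proof}

\begin{thm}\label{main}
For every $0<p<2$, the Fourier transform is a topological isomorphism
$$\cF:\cC^p(Y,\tau)\longrightarrow\PW^p(Y,\tau).$$
\end{thm}

The proof occupies the next section.

\section{The image of the Fourier transform}

\subsection{Moving contours}\label{moving}

Let $U$ be a flat and $g$ a vector valued Schwartz function on $U_\C$, not necessarily holomorphic. For $e\in U$ we put
$$\partial(e)g(\nu)=-i\tfrac{d}{dt}g(\nu+ite)|_{t=0}.$$
This is the usual derivative where $g$ is holomorphic. A \emph{term} on a flat $V\subset U$, with \emph{offset} $b\in U\cap V^\perp$, is a finite sum
$$\Phi(\nu,X)=\sum_j\Psi_j(\nu,X)\,\partial(u_j)g(\nu+b),$$
where the $\Psi_j$ are series on $V$ and $u_j\in S(U\cap V^\perp)$. For $\nu_1\in V$ off the polar hyperplanes of the $\Psi_j$, put
$$I(\Phi,\nu_1)=\int_{\nu_1+iV}\Phi(\nu,X)\,d\nu.$$
We use Lebesgue measure, and evaluation at $0$ if $V=0$.

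Suppose that $\nu_1$ is near a point $\nu_0\in V$. The factors of the denominator that vanish at $\nu_0$ can be written as $\la\nu-\nu_0,\beta_j\ra$, $j=1,\dots,m$, with $\beta_j\in V$ and $\la\nu_1-\nu_0,\beta_j\ra>0$. The other factors are harmless multipliers of the Schwartz space. Put $\beta(t)=\sum t_j\beta_j$ and $\widehat q(Z)=\int_Vq(z)e^{i\la z,Z\ra}dz$. For a Schwartz function $q$ on $V$,
\begin{equation}\label{rays}
\int_V\frac{q(z)e^{i\la z,X\ra}\,dz}{\prod_j\la\nu_1-\nu_0+iz,\beta_j\ra}
=\int_{\R_+^m}e^{-\la\nu_1-\nu_0,\beta(t)\ra}\,\widehat q\,(p_VX-\beta(t))\,dt .
\end{equation}
The $\beta_j$ lie in an open half space, so $|\beta(t)|\ge c|t|$. We draw two conclusions, for fixed $X$.

(a) The function $I(\Phi,\cdot)$ extends continuously to the closure of each component of the complement of the polar hyperplanes. Its gradient is the same integral with $g$ replaced by $\bar\partial g$. So on compact sets the gradient is bounded, uniformly up to the hyperplanes, by a Schwartz seminorm of $\bar\partial g$ on $\nu_1+b+iU$.

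(b) Let $\nu_1$ cross a single polar hyperplane $ce+V'$ at the point $ce+\nu_1'$, where $e\in V$ is a unit normal to the flat $V'$. By the Sokhotski--Plemelj formula, $I(\Phi,\cdot)$ jumps by $\pm2\pi I(\Phi',\nu_1')$. Here $\Phi'(\nu')$ is the residue of $\Phi(\nu'+ze)$ at $z=c$, computed with the derivatives $\partial(e)$. It is a term on $V'$ with offset $b+ce$, and its exponents are among those of the $\Psi_j$ shifted by $ce$.

Now fix $\eta\in\af^*$ and a finite collection of terms. At time $t>0$ we base each term on $V$ at $tp_V\eta$, and we let $t$ vary monotonically. Whenever a base point crosses a polar hyperplane, we add the term from (b), with the constant that cancels the jump. At that moment $tp_V\eta=ce+tp_{V'}\eta$, so the new term starts at its proper base point. We call this procedure \emph{the flow}.

Dimensions drop at each step, and in a bounded time only finitely many hyperplanes occur. For $\eta$ outside a finite union of affine hyperplanes, the polar hyperplanes are crossed one at a time, and none at the final time. The flow has three properties.
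\begin{itemize}
\item The sum of the integrals changes only through $\bar\partial g$, as in (a).
\item Along a term and its descendants, the point $b+tp_V\eta$ is continuous in $t$. Its velocity is $p_V\eta$, where $V$ is the current flat.
\item The final collection of terms depends on $\eta$ only through the order of the crossing times among themselves and relative to the initial and final time. The crossing times are rational functions of $\eta$.
\end{itemize}

We apply the flow to the antidominant vectors
$$\eta_s=-(\e+s)\rho+s^2\zeta\qquad(s\ge0\text{ small}).$$
Here $\zeta$ is fixed and not parallel to any of the exceptional hyperplanes. Then the flow is defined for all small $s>0$. Its final collection of terms does not depend on $s$, and neither does the side of each polar hyperplane on which $p_V\eta_s$ lies.

\subsection{The expansion coming from the Plancherel formula}

Let $\varphi\in\PW^p(Y,\tau)$. The equations \eqref{fe} are Arthur--Campoli relations. So by (E5) there is a unique $f\in\cC^2(Y,\tau)$ with $\cF_Ff=\varphi_F$ on $i\af_F^*$ for all $F$.

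By Whitney's theorem we extend $\pi_F\varphi_F$ to a Schwartz function $g_F$ on $\af_{F,\C}^*$. Then $\bar\partial g_F$ vanishes to infinite order on $T_F$. If $f\in\cS(Y,\tau)$, we choose $g_F$ holomorphic on a slightly larger tube.

\begin{prop}\label{first}
For each flat $V$ there is a finite sum $\Phi_V[\varphi]$ of terms on $V$, with series and offsets independent of $\varphi$, which has the following properties. Its terms are built from the functions $g_F\circ w^{-1}$ on $w\af_F^*$, and their offsets satisfy $b+p_V\eta_0\in B_p$. For $X\in\af^+$,
\begin{equation}\label{exp1}
f(X)=\lim_{s\to0^+}\sum_VI(\Phi_V[\varphi],p_V\eta_s).
\end{equation}
If $f\in\cS(Y,\tau)$, then \eqref{exp1} holds without the limit for all small $s>0$.
\end{prop}

\begin{proof}
In $f=\sum c_F\cJ_F\varphi_F$ the integrands are holomorphic on tubes around $i\af_F^*$. Move each contour to a small generic base point, and split $E_F$ by Lemma \ref{split}. This writes $f(X)$ as a sum of integrals of the \emph{initial terms}
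$$c_F\,\Psi_{F,w}(\nu,X)\,\pi_F(w^{-1}\nu)^{-1}g_F(w^{-1}\nu)\qquad(\nu\in w\af_{F,\C}^*).$$
Fix a small $t_0>0$. Move the base point of each term on $V$ to $t_0p_V\eta_s$ along a short generic path, and do the same with the new terms that arise. Only hyperplanes through $0$ are crossed, so all offsets are $0$. The result can be taken independent of $s$.

Now run the flow from $t_0$ to $1$. At time $t$ every term satisfies
$$b+tp_V\eta_s=\int_0^tp_{V(t')}\eta_s\,dt'$$
for some step function $V(\cdot)$ with values in the flats. By \eqref{proj} this point lies in $\conv(W\eta_s)\subset(1+Cs)B_p$. Letting $s\to0$ gives the assertion on offsets. Moreover, $\bar\partial g_F$ is only evaluated within distance $O(s)$ of $T_F$. By (a), the sum of the integrals changes by $O(s)$. If $f\in\cS(Y,\tau)$ and $s$ is small, it does not change at all.
\end{proof}

\subsection{The expansion coming from the inversion formula}

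We first show that such expansions are unique.

\begin{lem}\label{unique}
For each flat $V$ and $f\in\cS(Y,\tau)$, let $\Theta_V[f](\nu,X)$ be a fixed finite sum of expressions
$$\Psi(\nu,X)\,\partial(u)(\pi\cF_\emptyset f)(w(\nu+b)).$$
Here $\Psi$ is a series on $V$, $w\in W$, $b\in V^\perp$, $u\in S(wV^\perp)$, and $\pi\in\Pi(\af^*)$ clears the poles of $E_\emptyset^*$ along $w(b+V)$. Suppose that, for some base points $\nu_V\in V$ off the poles,
$$\sum_V\int_{\nu_V+iV}\Theta_V[f](\nu,X)\,d\nu=0\qquad(f\in\cS(Y,\tau),\ X\in\af^+).$$
Then all $\Theta_V$ vanish.
\end{lem}

\begin{proof}
Otherwise let $k$ be the largest dimension of a flat with $\Theta_V\ne0$. By (E2), $\Theta_V[D_hf](\nu,X)$ depends on $h$ only through its derivatives normal to $V$, of order less than some $m$, at points $\nu+b$. Here $b$ runs over a finite subset of $\bfr_\R^*$ orthogonal to $V$. Let $\mathcal L$ be the finite set of $W_\bfr$-conjugates of the affine spaces $b+V_\C$ with $\dim V=k$.

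Any subvariety of dimension less than $k$ is contained in the zero set of an invariant polynomial that does not vanish identically on any $L\in\mathcal L$. Choose such a polynomial $h_0$, vanishing to high order on the spaces $b+V_\C$ with $\dim V<k$, and on the translates by $b$ of the relevant polar hyperplanes in the flats of dimension $k$. Put $f_0=D_{h_0}e^\Omega f$. For $f_0$ and all $D_hf_0$, only flats of dimension $k$ contribute. The integrands have Gaussian decay and no poles between $\nu_V$ and $0$. So we may take all $\nu_V=0$.

Let $I_L$ be the ideal of $L$, and $p_L$ the orthogonal projection onto its direction. The cokernel of
$$\C[\bfr_\C^*]\longrightarrow\prod_{L\in\mathcal L}\C[\bfr_\C^*]/I_L^m$$
is supported in dimension less than $k$. It is therefore annihilated by an invariant polynomial $h_1$ that does not vanish identically on any $L$. Given an invariant polynomial $P$, we can thus find $h$ with $h\equiv h_1\cdot(P\circ p_L)$ modulo $I_L^m$ for all $L$. By averaging we make $h$ invariant. With $f_1=D_{h_1}f_0$ we get $\Theta_V[D_hf_0]=P(\nu)\Theta_V[f_1]$. Hence
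$$\sum_{\dim V=k}\int_{iV}P(\nu)\,\Theta_V[f_1](\nu,X)\,d\nu=0.$$

So the $W_\bfr$-average of the measure $\sum_V\Theta_V[f_1]\,d\nu$ on $i\bfr_\R^*$ has no nonzero moments. It has Gaussian decay, and therefore vanishes. For generic $\nu\in iV$ this means that a combination, with positive coefficients, of the functions $\Theta_{V'}[f_1](\nu',\cdot)$ is zero, where $\nu'\in iV'\cap W_\bfr\nu$. Each $\nu'$ determines its flat $V'$, and it is the imaginary part of all exponentials in the corresponding expansion. By uniqueness of such expansions, $\Theta_V[f_1](\nu,\cdot)=0$.

Finally, $f\mapsto\Theta_V[f](\nu,X)$ factors through a finite dimensional module for the invariant differential operators, with characters $\nu+b$. For generic $\nu$ the operator $D_{h_0h_1}e^\Omega$ is invertible on this module. So $\Theta_V=0$, a contradiction.
\end{proof}

Write $\Phi_V[\varphi]$ over a common denominator $\pi\in\Pi(V)$, valid near $p_V\eta_0+iV$:
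$$\Phi_V[\varphi](\nu,X)=\pi(\nu)^{-1}\sum_\xi q_\xi[\varphi](\nu,X)e^{(\nu+\xi-\rho)(X)}.$$
Call $\xi$ \emph{good} for $V$ if
\begin{equation}\label{good}
\xi+p_V\eta_s\le\eta_s
\end{equation}
for all $s$ in a fixed small interval $[0,s_0]$.

\begin{prop}\label{cancel}
If $\xi$ is not good for $V$, then $q_\xi[\varphi](\nu,\cdot)=0$ for all $\varphi\in\PW^p(Y,\tau)$ and $\nu\in p_V\eta_0+iV$.
\end{prop}

\begin{proof}
First let $\varphi=\cF f$ with $f\in\cS(Y,\tau)$, and let $0<s\le s_0$. Start from (E3) at the base point $t_1\eta_s$ with $t_1$ large. Run the flow backwards to $t=1$. Here $g$ is a polynomial multiple of $\cF_\emptyset f$, holomorphic on a tube that contains all paths. We obtain
$$f(X)=\sum_VI(\Phi'_V[f],p_V\eta_s).$$
The exponents of a term with offset $b$ lie in $b-\N\Delta$. By \eqref{proj},
$$b+p_V\eta_s=t_1\eta_s-\int_1^{t_1}p_{V(t)}\eta_s\,dt\le t_1\eta_s-(t_1-1)\eta_s=\eta_s .$$
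So all exponents of $\Phi_V'[f]$ satisfy \eqref{good} for this $s$.

By (E4), the differences $\Phi_V[\cF f]-\Phi'_V[f]$, continued meromorphically in $\nu$, have the form considered in Lemma \ref{unique}. By Proposition \ref{first} the sum of their integrals is zero. Hence $\Phi_V[\cF f]=\Phi_V'[f]$. Since the left side does not depend on $s$, its exponents satisfy \eqref{good} for $0<s\le s_0$, and by continuity for $s=0$.

Now let $\xi$ not be good and $\nu\in p_V\eta_0+iV$. Each coefficient of $q_\xi[\varphi](\nu,\cdot)$ is a finite combination of derivatives of the $\pi_F\varphi_F$ at points $w^{-1}(\nu+b)$. These points lie in $T_F$ by Proposition \ref{first}. We have just seen that the combination annihilates all $\cF f$ with $f\in C_c^\infty(Y,\tau)$. So it is an Arthur--Campoli relation.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

Let $\varphi\in\PW^p(Y,\tau)$, and let $f\in\cC^2(Y,\tau)$ be as above. We evaluate the limit \eqref{exp1} by \eqref{rays}, with $\nu_0=p_V\eta_0$. By Proposition \ref{cancel},
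$$f(X)=e^{(\eta_0-\rho)(X)}\sum_V\ \sum_{\xi\text{ good}}e^{\kappa(X)}J_{V,\xi}(X),\qquad\kappa=\xi+p_V\eta_0-\eta_0,$$
where
$$J_{V,\xi}(X)=\sum_\gamma X^\gamma\int_{\R_+^m}\widehat{q_{\xi,\gamma}}\,(p_VX-\beta(t))\,dt.$$
The multi-indices $\gamma$ range over a fixed finite set. Every Schwartz seminorm of $q_{\xi,\gamma}$ is at most $(1+|\xi|)^n\|\varphi\|$. Here and below $\|\varphi\|$ denotes some continuous seminorm on $\PW^p(Y,\tau)$, and by Cauchy's estimates $n$ does not depend on the seminorm.

Put $u=p_V(\eta_{s_0}-\eta_0)$. Then $\la u,\beta_j\ra>0$ for all $j$. Since $\eta_{s_0}-\eta_0$ is strictly antidominant, \eqref{good} gives a constant $c>0$ with
$$\kappa(X)\le0,\qquad\kappa(X)+u(X)\le-2c|X|\qquad(X\in\af^+).$$
So for each $X$, at least one of the following holds.
\begin{itemize}
\item $\kappa(X)\le-c|X|$. We then use that $J_{V,\xi}$ has polynomial growth.
\item $u(X)\le-c|X|$. Pairing with $u$ shows that $|p_VX-\beta(t)|\ge c'(|X|+|t|)$. So $J_{V,\xi}(X)$ is smaller than any power of $|X|$.
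\end{itemize}
In both cases, for every $l$,
$$e^{\frac12\kappa(X)}|J_{V,\xi}(X)|\le(1+|\xi|)^n(1+|X|)^{-l}\|\varphi\|.$$
We sum over $\xi$ by \eqref{sum}. Since $\eta_0-\rho=-\frac2p\rho$, we obtain
$$|f(X)|\le\delta(X)^{-n'}(1+|X|)^{-l}e^{-\frac2p\rho(X)}\|\varphi\|,$$
with $n'$ independent of $l$ and $\varphi$.

The same estimate applies to $e^{t\Omega}\Omega^kf$, uniformly for $0<t\le1$, because this function corresponds to $(e^{t\omega_F}\omega_F^k\varphi_F)_F$. By Lemma \ref{walls}, $f\in\cC^p(Y,\tau)$, and $f$ depends continuously on $\varphi$. The functions $\cF_Ff$ and $\varphi_F$ agree on $i\af_F^*$, hence on $T_F$. Together with Proposition \ref{forward}, this proves the theorem. \qed

\section{The Radon transform and the individual series}

\subsection{Kernel and image of the Radon transform}

Let $A=\exp\af$. The Radon transform of an integrable $\tau$-spherical function is determined by
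$$\cR f(a)=\Bigl(\int_Nf(anv\cdot y_o)\,dn\Bigr)_{v\in\cW}\qquad(a\in A).$$
It belongs to $L^1(A)$ by Fubini's theorem. Unfolding the definition of the Eisenstein integral over the open orbits of the minimal parabolic subgroup gives
\begin{equation}\label{RF}
\int_Aa^{\rho-\lambda}\cR f(a)\,da=c(\lambda)\cF_\emptyset f(\lambda)\qquad(\re\lambda=\rho,\ \lambda\text{ generic}).
\end{equation}
Here $c(\lambda)$ is the meromorphic, generically invertible matrix by which the Eisenstein integrals are normalized. For $f\in C_c^\infty(Y,\tau)$ this is well known, see \cite{Kr} and \cite[\S5]{Ku}. By Proposition \ref{forward} and density it extends to $\cC^1(Y,\tau)$.

\begin{cor}\label{radon}
\begin{enumerate}
\item Let $p\le1$. The kernel of $\cR$ on $\cC^p(Y,\tau)$ is mapped by $\cF$ onto the tuples in $\PW^p(Y,\tau)$ with $\varphi_\emptyset=0$. The image of $\cR$ consists of the integrable functions on $A$ whose transform \eqref{RF} equals $c\varphi_\emptyset$ for some $\varphi\in\PW^p(Y,\tau)$.
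\item The map $\cF_\emptyset$ is a bijection from $\cS(Y,\tau)$ onto the space of meromorphic functions $\phi:\af_\C^*\to\cH_\emptyset$ such that, for every $p$, one has $\pi_\emptyset\phi\in\cS(T_\emptyset)\otimes\cH_\emptyset$ and $\phi$ satisfies the Arthur--Campoli relations involving only $F=\emptyset$. By \eqref{RF} this describes $\cR(\cS(Y,\tau))$.
\end{enumerate}
\end{cor}

\begin{proof}
An element of $\cS(T_\emptyset)$ is determined by its values on $\rho+i\af^*$. So (1) follows from Theorem \ref{main} and \eqref{RF}.

For (2), note that by (E4) each $\cF_Ff$ is obtained from $\cF_\emptyset f$ by a fixed Laurent functional. This gives injectivity. Given $\phi$, apply the same functionals to it and call the results $\varphi_F$. On any finite set, $\phi$ agrees to any order with the transform of a test function. Hence $\pi_F\varphi_F$ is holomorphic near $T_F$, and the tuple $\varphi$ satisfies all relations. It decreases rapidly by \eqref{div}. So $\varphi\in\PW^p(Y,\tau)$ for every $p$, and Theorem \ref{main} applies.
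\end{proof}

\subsection{Integrable functions in a single series}

Let $q_{w,\xi}$ be the coefficients of the series $\Psi_{F,w}$ in Lemma \ref{split}. Call the pair $(w,\xi)$ \emph{$p$-integrable} if
\begin{equation}\label{integ}
\xi(X)+\e\rho(X)<0\qquad\text{for all nonzero }X\in\overline{\af^+}\cap(w\af_F^*)^\perp.
\end{equation}
For generic $\nu$, let $\cH_F^p(\nu)$ be the space of $\psi\in\cH_F$ such that $q_{w,\xi}(w\nu,\cdot)\psi=0$ for all pairs that are not $p$-integrable. Condition \eqref{integ} persists when $\xi$ is lowered. Hence $\cH_F^p(\nu)$ is stable under $\omega_F(\nu)$.

For $F=\Delta$, \eqref{integ} is the usual condition for a discrete series to lie in $L^p$. For $F=\emptyset$ it is void. In between it concerns the directions in the Levi subgroup, but with the $\rho$ of $G$.

\begin{thm}\label{closure}
The closure of $\cC^p(Y,\tau)\cap L^2(Y,\tau)_{[F]}$ in $L^2$ is
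$$\{f\in L^2(Y,\tau)_{[F]}:\ \cF_Ff(\nu)\in\cH_F^p(\nu)\text{ for almost all }\nu\in i\af_F^*\}.$$
For $p=1$, analytic vectors of $L^1(Y)$ are dense in this space. In particular $\cA\cap L^2(Y)_{[\emptyset]}$ is dense in the most continuous part $L^2(Y)_{[\emptyset]}$.
\end{thm}

\begin{proof}
Let $f\in\cC^p(Y,\tau)\cap L^2(Y,\tau)_{[F]}$, $\varphi=\cF f$ and $V=w\af_F^*$. Only the $\varphi_{F'}$ with $F'$ associated to $F$ are nonzero. So $\Phi_V[\varphi]$ consists of initial terms. By (E5), each of them is a positive multiple of $\Psi_{F,w}(\nu,X)\varphi_F(w^{-1}\nu)$.

If $\xi$ is not good for $V$, its coefficient in this function vanishes on $p_V\eta_0+iV$ by Proposition \ref{cancel}, and hence on the whole tube. If $\xi$ is good, then \eqref{good} with $s=s_0$ implies \eqref{integ}. Thus $\varphi_F(\nu)\in\cH_F^p(\nu)$ for generic $\nu$. This is a closed condition in $L^2$.

Conversely, let $(w,\xi)$ be $p$-integrable. By the separation theorem for convex sets, there is $b\in w\af_F^*$ with
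$$\xi+b+\e\rho<0\quad\text{on }\overline{\af^+}\setminus\{0\}.$$
The same $b$ works for all elements of $\xi-\N\Delta$. A subset of $\Xi-\N\Delta$ has only finitely many maximal elements for the order defined by $\N\Delta$. So finitely many $b$ suffice. Choose $R$ larger than their norms.

By Cramer's rule, $\cH_F^p(\nu)$ is generically spanned by finitely many sections $\psi_i$ that are holomorphic and of polynomial growth on $|\re\nu|\le R$. Let $\pi$ clear the poles of all $\Psi_{F,w}(w\nu,X)$ on this tube. For a polynomial $P$ put
$$\psi(\nu)=\pi(\nu)P(\nu)e^{\la\nu,\nu\ra}\psi_i(\nu),\qquad f=\cJ_F\psi.$$
Expand $f$ by Lemma \ref{split}, and move the contour of the $(w,\xi)$-summand to $\re w\nu=b$. No poles are met. By \eqref{sum},
$$|f(X)|\le C\delta(X)^{-n}e^{-\frac2p\rho(X)-c|X|}$$
for some $c>0$. The same holds for $e^{t\Omega}\Omega^kf$, uniformly for $0<t\le1$. Lemma \ref{walls} gives $f\in\cC^p(Y,\tau)$.

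The argument also applies to $f'=\cJ_F(e^{-\omega_F/2}\psi)$. For $p=1$ the function $f=e^{\Omega/2}f'$ is therefore an analytic vector of $L^1(Y)$, since the heat semigroup produces analytic vectors \cite{R}.

An $L^2$-section of $\cH_F^p(\nu)$ orthogonal to all these $\psi$ is zero, because a function with Gaussian decay is determined by its moments. By (E5), the functions $f$ thus span a dense subspace of the space in the theorem. The last assertion follows by taking $F=\emptyset$ and letting $\tau$ vary.
\end{proof}

\subsection{Concluding remarks}

\subsubsection{The group case}\label{group}
It was conjectured in \cite{Kr} that the functions in $\cA$ orthogonal to the most continuous part are dense in the sum of the series induced from integrable representations of Levi subgroups. Condition \eqref{integ} suggests that this is too much to ask, and here is a direct counterexample.

Take $Y=\mathrm{SL}(3,\R)$, viewed as a symmetric space, and let $\rho'=(1,0,-1)$. The $K$-finite matrix coefficients of the minimal principal series $\pi_{\chi,\lambda}$ are bounded, uniformly on the closed tube over $\conv(W\rho')$. Let $f\in L^1\cap L^2$ be orthogonal to the most continuous part. Then the matrix entries of $\pi_{\chi,\lambda}(f)$ are continuous on this tube, holomorphic inside and zero for imaginary $\lambda$. So they vanish on the whole closed tube.

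The discrete series of $\mathrm{SL}(2,\R)$ of weight $3$ is integrable, and it embeds in a principal series with parameter $(1,-1)$. The representations of $\mathrm{SL}(3,\R)$ unitarily induced from it therefore embed in $\pi_{\chi,\lambda}$ with $\re\lambda=(1,-1,0)\in W\rho'$. Hence $f$ is orthogonal to this entire series.

\subsubsection{The next steps}
By the invariant Sobolev inequality, the $K$-finite elements of $\cA$ lie in $\cC^q(Y)$ for every $q>1$. So Theorem \ref{closure} also determines the closure of $\cA\cap L^2(Y)_{[F]}$, except for exponents that satisfy \eqref{integ} with $p=1$ only as a weak inequality. We have not decided this borderline case in general.

All our estimates depend on $\tau$. It would be of interest to make them uniform, and so to describe the image of $\cC^p(Y)$ without the assumption of $K$-finiteness.

\end{document}
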